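\documentclass[12pt,twoside]{article}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newcommand{\Spin}{\mathbf{Spin}}
\newcommand{\SO}{\mathbf{SO}}
\begin{document}
\title{\bf Finite quotients of spinor groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
{\it Let $q$ be a nondegenerate quadratic form of dimension at least $3$ over an infinite field $k$ of any characteristic. We prove that every finite quotient of the abstract group $\Spin(q)(k)$ is solvable. Rapinchuk, Segev and Seitz conjectured that this holds for the rational points of every reductive group over an infinite field, and proved it for multiplicative groups of division algebras. Our theorem settles their conjecture for all groups of types $A_1$ and $B_n$, and for the groups of type $D_n$ that come from quadratic forms. It applies also to the norm one group of a biquaternion algebra, and it shows that the finite quotients of the multiplicative loop of an octonion division algebra are solvable. The proof reduces to a statement about a quaternion division algebra $Q$ : no normal subgroup of $Q^*$ has a nonsolvable finite quotient.}
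\end{abstract}

\section{\bf Introduction}
This paper is about the finite quotients of spinor groups over arbitrary infinite fields. Let $k$ be such a field and $q$ a nondegenerate quadratic form over $k$ of dimension at least $3$. We show that any homomorphism from $\Spin(q)(k)$ to a finite group has solvable image. No continuity is assumed, and nothing is assumed about the arithmetic of $k$. The case of interest is that of anisotropic $q$, where finite quotients can be plentiful. For example, if $q$ is an anisotropic ternary form over $\mathbb{Q}_p$, then $\Spin(q)(\mathbb{Q}_p)$ is profinite and not solvable, so it has finite quotients of arbitrarily large derived length.

A {\bf conjecture of Rapinchuk, Segev and Seitz} (\cite{RSS}) says that if $\mathbf{G}$ is a connected reductive group over an infinite field $k$, then all finite quotients of $\mathbf{G}(k)$ are solvable. The main theorem of (\cite{RSS}) proves this for the multiplicative group $D^*$ of a finite dimensional division algebra. It was preceded by the case of degree $3$ (\cite{RoS1}) and by the exclusion of nonabelian simple quotients (\cite{Se}, \cite{SS}).

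We recall what else is known. For a simple, simply connected isotropic group, Tits' simplicity theorem (\cite{T}) shows that every finite quotient factors through the Whitehead group. The question then belongs with the Kneser-Tits problem; see (\cite{G}), and (\cite{Vo}) for recent work on solvability. Over a global field the conjecture follows from the Margulis-Platonov conjecture. For spinor groups the latter goes back to Kneser (\cite{Kn1}) and Margulis (\cite{Ma}), and a proof for all groups has recently been announced in (\cite{O}). These results depend on the arithmetic of global fields. As far as we know, over a general field the conjecture was open even for simply connected groups of type $A_1$.

The theorem on $D^*$ does not directly give the same statement for $SL(1,D)$. A normal subgroup of finite index in $SL(1,D)$ could have infinitely many conjugates under $D^*$, because $D^*/k^*SL(1,D)$ is usually infinite. In that case it does not give rise to a finite quotient of $D^*$. The spinor norm puts the same obstacle between $\Spin(q)$ and $\SO(q)$.

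Our strategy is modelled on Thakur's work on Albert algebras (\cite{Th}). There the structure group is studied through its $U$-operators and through the stabilizers of small subalgebras. Two conjugate cubic subfields generate a subalgebra of dimension at most $9$, whose stabilizer is a classical group that can be handled explicitly. Here the $U$-operators are those of the Jordan algebra of $q$, which are products of two reflections up to scalars. Four conjugate reflections act on a subspace of dimension at most $4$, whose orthogonal group is described by a quaternion algebra. By a theorem of Flavell, Guest and Guralnick and of Gordeev, Grunewald, Kunyavskii and Plotkin, four conjugates are enough to detect nonsolvability. The main work is therefore the quaternion case.
\vskip1mm
\noindent
{\bf Remark :} We do not prove the conjecture for all reductive groups. In particular, we leave open the general anisotropic unitary groups and the anisotropic groups of exceptional type. Like the proof in (\cite{RSS}), ours depends on the classification of finite simple groups, which enters through Theorems \ref{four} and \ref{minimal}.
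\vskip1mm
\noindent
{\bf Plan of the paper :} Throughout, $k$ is an infinite field, with no restriction on its characteristic. In \S 2 we collect the facts we need on quadratic forms and finite groups, and state our results. In \S 3 we study all conjugates of a finite quotient of a normal subgroup at once, which gets around the obstacle described above. \S 4 treats quaternion algebras, and the main theorem is proved in \S 5. In \S 6 we derive the consequences for reductive groups, and in \S 7 those for octonion algebras.

\section{\bf Preliminaries and results}
Our references for quadratic forms and their groups are (\cite{EKM}), (\cite{Kn2}) and (\cite{KMRT}). Algebraic groups are written in boldface, and abstract groups in ordinary type.
\vskip1mm
\noindent
{\bf Quadratic forms and reflections :} Let $q$ be a quadratic form on a finite dimensional $k$-vector space $V$, with polar form $b(x,y)=q(x+y)-q(x)-q(y)$. We call $q$ {\bf nondegenerate} if the radical of $b$ is zero, or is a line on which $q$ does not vanish. The second case occurs only for odd dimension in characteristic $2$. All forms below are nondegenerate of dimension at least $3$.

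We write $O(q)$ for the group of isometries of $q$ and $GO(q)$ for its group of similarities. A vector $v$ with $q(v)\neq 0$ defines the {\bf reflection}
$$r_v(x)=x-b(x,v)q(v)^{-1}v.$$
We have $r_v^2=1$ and $gr_vg^{-1}=r_{gv}$ for $g\in O(q)$. Also, $r_v=1$ exactly when $v$ is in the radical of $b$. Since $k$ is infinite, $O(q)$ is generated by reflections, by the Cartan-Dieudonn\'e theorem (see \cite{Kn2}, \S 3). By Witt's theorem (\cite{EKM}, Thm. 8.3), two vectors outside the radical of $b$ with the same value of $q$ lie in one $O(q)$-orbit.

If $e\in V$ satisfies $q(e)=1$, then $V$ is a quadratic Jordan algebra with identity $e$. For $q(a)\neq 0$, its $U$-operator is $U_a=q(a)r_ar_e$.
\vskip1mm
\noindent
{\bf Spinor groups :} Put $Spin(q)=\Spin(q)(k)$ and $SO(q)=\SO(q)(k)$, and let $\Omega(q)$ be the image of $Spin(q)$ in $SO(q)$. The kernel of $Spin(q)\rightarrow\Omega(q)$ is central, and $\Omega(q)$ is normal in $GO(q)$. The index of $SO(q)$ in $O(q)$ is at most $2$, and the spinor norm embeds $SO(q)/\Omega(q)$ in $k^*/k^{*2}$. Hence $\Omega(q)$ contains the second derived group $O(q)''$.

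Let $W\subset V$ be a subspace on which $b$ is nondegenerate, and let $q_W$ be the restriction of $q$. Extending isometries by the identity on $W^{\perp}$, we regard $O(q_W)$ as a subgroup of $O(q)$. It contains the reflections $r_v$ with $v\in W$, and $\Omega(q_W)\subset\Omega(q)$.

For a quaternion algebra $Q$, let $SL(1,Q)$ be the group of elements of reduced norm $1$. If $q$ has dimension $3$, then $Spin(q)\cong SL(1,Q)$ for a quaternion algebra $Q$ over $k$. In dimension $4$ the same holds with $Q$ a quaternion algebra over a quadratic \'etale extension of $k$ (see \cite{KMRT}, \S 15, \S 26).
\vskip1mm
\noindent
{\bf Finite groups :} A group is {\bf locally finite} if its finitely generated subgroups are finite. An extension of a locally finite group by a locally finite group is locally finite. The {\bf solvable radical} of a finite group is its largest solvable normal subgroup. We use the following two theorems.

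\begin{theorem}[\cite{FGG}, \cite{GGKP}]\label{four}
Let $E$ be a finite group, and let $x\in E$ lie outside the solvable radical. Then some four conjugates of $x$ generate a nonsolvable subgroup of $E$.
\end{theorem}

\begin{theorem}[\cite{BW}, \cite{Tho}]\label{minimal}
Every nonabelian finite simple group has a subgroup isomorphic to one of
$$A_5,\quad PSL_3(3),\quad PSL_2(\ell),\quad PSL_2(2^p),\quad PSL_2(3^p),\quad Sz(2^p),$$
where $\ell\geq 7$ is a prime and $p$ is an odd prime.
\end{theorem}
\noindent
Here (\cite{BW}) shows that there is a subgroup which is a minimal simple group, and the minimal simple groups are listed in (\cite{Tho}).

We can now state our results.

\begin{theorem}\label{reductive}
Let $\mathbf{G}$ be a connected reductive group over $k$. Assume that the simply connected cover of its derived group is a product of Weil restrictions $R_{k_i/k}\Spin(q_i)$, where $k_i/k$ is finite separable and $q_i$ is a quadratic form over $k_i$. Then every finite quotient of $\mathbf{G}(k)$ is solvable.
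\end{theorem}

\begin{corollary}\label{types}
The conjecture of Rapinchuk, Segev and Seitz holds for all absolutely almost simple groups of type $A_1$ or $B_n$. It holds for the groups of type $D_n$ whose simply connected cover is the spinor group of a quadratic form. It also holds for $\mathbf{SL}(1,D)$, where $D$ is a biquaternion algebra.
\end{corollary}
\noindent
These follow from our {\bf Main theorem} :

\begin{theorem}\label{Main}
Let $q$ be a nondegenerate quadratic form of dimension at least $3$ over an infinite field. Then every finite quotient of $Spin(q)$ is solvable.
\end{theorem}
\noindent
The proof rests on the following result, which is stronger than the case of dimension $3$.

\begin{theorem}\label{quaternion}
Let $Q$ be a quaternion division algebra and $\Lambda$ any normal subgroup of $Q^*$. Then every finite quotient of $\Lambda$ is solvable.
\end{theorem}

\section{\bf Conjugates of a finite quotient}
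Let $\Gamma$ be a group, $\Lambda$ a normal subgroup and $\pi:\Lambda\rightarrow F$ a homomorphism onto a finite group. Put
$$N=\bigcap_{\gamma\in\Gamma}\gamma^{-1}(\ker\pi)\gamma,\qquad H=\Gamma/N,\qquad M=\Lambda/N.$$
Then $M$ is normal in $H$, and $\pi$ factors through $M$. For $h\in H$ we define
$$\pi_h:M\rightarrow F,\qquad \pi_h(x)=\pi(hxh^{-1}).$$
By the definition of $N$, the kernels of the $\pi_h$ have trivial intersection. We keep this notation in \S 4 and \S 5. The group $M$ may be infinite, but we can work with its finite subgroups.

\begin{lemma}\label{locfin}
The group $M$ is locally finite, and its exponent divides $|F|$. If $E\subset M$ is a nonsolvable finite subgroup, then $\pi_h(E)$ is nonsolvable for some $h\in H$.
\end{lemma}
\begin{proof}
A finitely generated subgroup $E\subset M$ has only finitely many homomorphisms to $F$. So finitely many of the $\pi_h$ already embed $E$ in the product of the corresponding groups $\pi_h(E)\subset F$. All three assertions follow.
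\end{proof}

The next result shows that a nonabelian simple quotient of $\Lambda$ reappears as a subgroup of $H$. The argument goes back to P. Hall (\cite{H}). It is the one used to construct word maps with prescribed values on a finite simple group (see \cite{Lu}).

\begin{proposition}\label{section}
Suppose that $F$ is a nonabelian simple group. Then $M$ has a subgroup $S\cong F$ such that, for every $h\in H$, the map $\pi_h|S:S\rightarrow F$ is either trivial or an isomorphism.
\end{proposition}
\begin{proof}
Choose a free group $\Phi$ of finite rank and a homomorphism $f:\Phi\rightarrow M$ such that $\varphi=\pi_1\circ f$ is surjective. Let $K_0=\ker\varphi$. There are finitely many homomorphisms $\Phi\rightarrow F$. Let $K_1,\ldots,K_m$ be those of their kernels that differ from $K_0$, and put $R=K_1\cap\cdots\cap K_m$.

Let $i\geq 1$. The index of $K_i$ is at most $|F|$, which is the index of $K_0$. Hence $K_i\not\subset K_0$. So $\varphi(K_i)$ is a nontrivial normal subgroup of $F$, and therefore equals $F$. The group $R$ contains the iterated commutator $[\ldots[[K_1,K_2],K_3],\ldots,K_m]$. Since $F$ is perfect, it follows that $\varphi(R)=F$.

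Put $S=f(R)$. For every $h\in H$, the kernel of $\pi_h\circ f$ either equals $K_0$ or contains $R$, and the first case occurs for $h=1$. Since the $\pi_h$ separate the elements of $M$, the kernel of $f|R$ is $R\cap K_0$. Thus
$$S\cong R/(R\cap K_0)\cong F.$$
In the first case $\pi_h|S$ is injective, hence an isomorphism. In the second case it is trivial.
\end{proof}

\section{\bf Quaternion algebras and finite quotients}
Call a group $\Gamma$ {\bf reversing} if for all $x,y\in\Gamma$ there exists $d\in\Gamma$ with
$$d^2=1,\qquad dxd^{-1}=x^{-1},\qquad dyd^{-1}=y^{-1}.$$
A quotient of a reversing group is reversing. The following classical fact is all we need about quaternions. Such inverting elements are also used in (\cite{RoS2}) to study normal subgroups of $Q^*$.

\begin{lemma}\label{reversing}
Let $Q$ be a quaternion division algebra over $k$. Then $Q^*/k^*$ is reversing.
\end{lemma}
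\begin{proof}
Let $T$ be the reduced trace, and put $\overline{x}=T(x)-x$. Since $x\overline{x}\in k^*$, the class of $\overline{x}$ in $Q^*/k^*$ is the inverse of the class of $x$.

Suppose first that $x,y\in Q^*$ do not commute, and let $d=xy-yx\in Q^*$. As $T(d)=0$, we have $d^2\in k^*$. Since $x^2-T(x)x$ is central,
$$dx+xd=x^2y-yx^2=T(x)d.$$
Hence $dxd^{-1}=\overline{x}$, and by symmetry $dyd^{-1}=\overline{y}$.

Now suppose that $x$ and $y$ commute. If both are central, take $d=1$. Otherwise we may assume $x\notin k$, and then $y\in k[x]$. Apply the first case to $x$ and any element not commuting with $x$. The resulting $d$ acts by $z\mapsto\overline{z}$ on all of $k[x]$.
\end{proof}

We next find finite groups that cannot occur in a reversing group. Pairs of generators of finite simple groups that are inverted by an automorphism are studied in (\cite{LL}). For our purpose it is simpler to look at solvable subgroups.

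For a finite field $\mathbb{F}$ and $\lambda\in\mathbb{F}^*$, let $B(\mathbb{F},\lambda)$ be the group of maps $z\mapsto\lambda^iz+c$, with $i\in\mathbb{Z}$ and $c\in\mathbb{F}$.

\begin{lemma}\label{affine}
Assume that $\mathbb{F}$ has odd degree over its prime field, that $\lambda$ generates $\mathbb{F}$ as a field, and that $\lambda^2\neq 1$. Then $B(\mathbb{F},\lambda)$ is not isomorphic to a subgroup of a reversing group.
\end{lemma}
\begin{proof}
The group $B=B(\mathbb{F},\lambda)$ is generated by $x:z\mapsto z+1$ and $y:z\mapsto\lambda z$. If it embeds in a reversing group, then an element inverting $x$ and $y$ induces an automorphism $\theta$ of $B$ with $\theta(y)=y^{-1}$.

The translations form a normal Sylow subgroup of $B$, so $\theta$ preserves them. It therefore gives an additive automorphism of $\mathbb{F}$ that conjugates multiplication by $\lambda$ to multiplication by $\lambda^{-1}$. So $\lambda$ and $\lambda^{-1}$ have the same minimal polynomial over the prime field, and some field automorphism of $\mathbb{F}$ sends $\lambda$ to $\lambda^{-1}$. As $\lambda\neq\lambda^{-1}$, this automorphism has even order. This contradicts the assumption on the degree.
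\end{proof}

\begin{proposition}\label{subgroups}
A reversing group has no subgroup isomorphic to the symmetric group $S_5$. Every nonabelian finite simple subgroup of a reversing group contains a copy of $A_5$, and contains none of the other groups listed in Theorem \ref{minimal}.
\end{proposition}
\begin{proof}
In each of the groups to be excluded, we exhibit a subgroup $B(\mathbb{F},\lambda)$ to which Lemma \ref{affine} applies.
\begin{enumerate}
\item $S_5$ contains $B(\mathbb{F}_5,2)$.
\item In $PSL_3(3)$, the normalizer of a Sylow $13$-subgroup is $B(\mathbb{F}_{13},3)$.
\item A Borel subgroup of $PSL_2(\mathbb{F})$ is $B(\mathbb{F},\lambda)$, where $\lambda$ generates the group of squares in $\mathbb{F}^*$. For $|\mathbb{F}|=\ell$, $2^p$ or $3^p$ as in Theorem \ref{minimal}, the order of $\lambda$ is at least $3$. In the last two cases $\lambda$ is thus outside the prime field, so it generates $\mathbb{F}$.
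\item In $Sz(2^p)$, the center of a Sylow $2$-subgroup has order $2^p$. It is normalized by a cyclic group of order $2^p-1$, which permutes its nontrivial elements transitively (\cite{Su}). Together they form $B(\mathbb{F}_{2^p},\lambda)$, with $\lambda$ a generator of $\mathbb{F}_{2^p}^*$.
\end{enumerate}
The statement about $A_5$ now follows from Theorem \ref{minimal}.
\end{proof}

The group $A_5$ cannot be excluded in this way, since it occurs in $Q^*/\mathbb{R}^*$ for Hamilton's quaternions. Here we use that $M$ is normal in $H$.

\begin{lemma}\label{A5}
In the notation of \S 3, suppose that $H$ is reversing. Let $S\subset M$ be a subgroup isomorphic to $A_5$, and let $\tau$ be an automorphism of $S$. If some $d\in H$ with $d^2=1$ satisfies
$$\pi_{hd}(s)=\pi_h(\tau(s))\qquad\text{for all }h\in H,\ s\in S,$$
then $\tau$ is inner.
\end{lemma}
\begin{proof}
We have $\pi_{hd}(s)=\pi_h(dsd^{-1})$, and the $\pi_h$ separate the elements of $M$. So $dsd^{-1}=\tau(s)$ for all $s\in S$. If $\tau$ were outer, then $\langle S,d\rangle$ would have order $120$ and would map onto $Aut(S)\cong S_5$. It would thus be isomorphic to $S_5$, contrary to Proposition \ref{subgroups}.
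\end{proof}

To apply this lemma we must identify the simple group itself, and not just one of its subgroups.

\begin{proposition}\label{simple}
A nonabelian finite simple subgroup $S$ of a reversing group is isomorphic to $A_5$.
\end{proposition}
\begin{proof}
We first note a general obstruction, which also applies to covering groups.
\vskip1mm
\noindent
{\bf Claim :} Let $\mathbb{F},\lambda$ be as in Lemma \ref{affine}. If $S_5$ or $B(\mathbb{F},\lambda)$ is a subgroup of $S$, we have a contradiction.

This is Lemma \ref{affine} together with Proposition \ref{subgroups}. We shall also use the following form of Lemma \ref{affine}, valid in any degree. Let $\mathbb{F}$ have order $r=p^f\geq 7$ with $r\neq 9$, and let $\lambda$ have order at least $(r-1)/2$. Then $\lambda$ generates $\mathbb{F}$, and it is not conjugate to $\lambda^{-1}$. Indeed, otherwise its order would divide $2$, or $f$ would be even and its order would divide $\sqrt{r}+1$, whereas $(r-1)/2>\sqrt{r}+1$ for $r\geq 16$. The proof of Lemma \ref{affine} therefore excludes $B(\mathbb{F},\lambda)$.

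We now go through the finite simple groups. For groups of Lie type we use (\cite{C}), and for subgroups of the small and the sporadic groups we use (\cite{At}).
\vskip1mm
\noindent
{\bf Alternating groups :} For $n\geq 7$, the group $A_n$ contains $S_5$. In $A_6\cong PSL_2(9)$, a Borel subgroup is $B(\mathbb{F}_9,i)$ with $i^2=-1$. It is not excluded by the above, and we return to $A_6$ below.
\vskip1mm
\noindent
{\bf Sporadic groups :} Every sporadic group other than $J_1$ and $J_3$ contains one of $M_{11}$, $M_{22}$, $J_2$, $A_7$, $A_8$ or $S_5$. The groups $M_{11}$, $M_{22}$, $A_7$ and $A_8$ contain $S_5$, and $J_2$ contains $PSL_2(7)$. The groups $J_1$ and $J_3$ contain $PSL_2(11)$ and $PSL_2(19)$ respectively. The Tits group contains $PSL_3(3)$.
\vskip1mm
\noindent
{\bf Groups of Lie type :} A Suzuki group contains some $Sz(2^p)$. A Ree group of type ${}^2G_2$ contains $PSL_2(8)$, and one of type ${}^2F_4$ contains the Tits group.

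Let $S$ be any other group of Lie type, over a field $\mathbb{F}$ of order $r$. It contains a root subgroup $SL_2(r)$ or $PSL_2(r)$. Suppose $r\geq 7$ and $r\neq 9$. A Borel subgroup of this root subgroup is generated by a unipotent element $x$ and a diagonal element $y$. It has a normal Sylow subgroup $\mathbb{F}$, on which $y$ acts by a generator $\lambda$ of the squares. These are the only properties used in the proof of Lemma \ref{affine}, so $S$ is excluded.

There remain $r\in\{2,3,4,5,9\}$.
\begin{enumerate}
\item Suppose $S$ contains $SL_3(r)$ or $PSL_3(r)$. Then it contains $SL_3(2)\cong PSL_2(7)$, or $SL_3(3)=PSL_3(3)$, or $SL_3(5)\supset B(\mathbb{F}_5,2)$, and it is excluded.
\item Otherwise $S$ has type $A_1$, $B_2$, ${}^2A_2$, ${}^2A_3$ or ${}^2A_4$.
\begin{itemize}
\item For $r$ even, types $B_2$, ${}^2A_3$ and ${}^2A_4$ contain $Sp_4(2)\cong S_6$. The exception is $Sp_4(2)'\cong A_6$.
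\item For $r$ odd, these three types contain $\Omega_5(r)$. This group contains $S_5$, acting by permutation matrices multiplied by the sign, for a form chosen as follows. Take the sum of squares in six variables restricted to $\{z:\sum z_i=0\}$ if $r=5$. If $r=3$ or $9$, use the subgroup $S_6\subset\Omega_5(3)\cong PSp_4(3)$ listed in (\cite{At}). For $r=5$ the subgroup $S_6\subset PSp_4(5)$ is likewise listed there.
\item In type ${}^2A_2$, the group $PSU_3(3)$ contains $PSL_2(7)$, and $PSU_3(5)$ contains $A_7$. The groups $PSU_3(4)$ and $PSU_3(9)$ contain $B(\mathbb{F}_{13},3)$ and $B(\mathbb{F}_{73},8)$, the normalizers of their Sylow subgroups of orders $13$ and $73$.
\item In type $A_1$ the simple groups are $A_5$ and $A_6$.
\end{itemize}
\end{enumerate}
\noindent
{\bf The group $A_6$ :} The classification leaves $A_5$ and $A_6$. Suppose $S=A_6$ lies in a reversing group. The elements $x=(1\,2\,3)$ and $y=(2\,3\,4\,5\,6)$ generate $A_6$, and so do $x'=(1\,2\,3)$ and $y'=(1\,2)(3\,4\,5\,6)$. The second pair is inverted by the permutation $(1\,2)(4\,6)$, and the first by $(2\,3)(4\,6)$. Both of these are even, so we use a third pair instead. Let
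$$x''=(1\,2)(3\,4),\qquad y''=(2\,3\,5\,4\,6).$$
No automorphism need be computed for it, because we can argue inside $PSL_2(9)$.

Take $u=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $w=\left(\begin{smallmatrix}1&0\\c&1\end{smallmatrix}\right)$, where $c$ generates $\mathbb{F}_9^*$. By Dickson's theorem their images generate $PSL_2(9)$, and they are inverted by $\mathrm{diag}(1,-1)$. More generally, the identity in the proof of Lemma \ref{reversing} shows that a generating pair $(u,w)$ in $SL_2(9)$ is inverted by $uw-wu$, whose determinant is $2-\mathrm{tr}(uwu^{-1}w^{-1})$. Let $a,b,e$ be the traces of $u,w,uw$. Then this determinant equals
$$4-a^2-b^2-e^2+abe,$$
and every triple $(a,b,e)$ occurs for some pair.

Take $a=0$, $b=1+i$ and $e=i$, where $i^2=-1$. The determinant is $4-2i+1=-1+i$, which has order $8$ and so is a nonsquare. The images of $w$ and $uw$ in $PSL_2(9)$ have orders $5$ and $4$. No proper subgroup of $A_6$ has elements of both these orders, so the pair generates $S$. An element $d$ with $d^2=1$ inverting this pair therefore normalizes $S$, and acts on it as an element of $PGL_2(9)$ outside $PSL_2(9)$. Hence $\langle S,d\rangle\cong PGL_2(9)$.

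This group contains $B(\mathbb{F}_9,c)$. Since $c$ has order $8$, it is not conjugate to $c^{-1}$ over $\mathbb{F}_3$. The proof of Lemma \ref{affine} gives a contradiction.
\end{proof}

\begin{theorem}\label{normal}
Let $\Gamma$ be a reversing group and $\Lambda$ a normal subgroup. Then every finite quotient of $\Lambda$ is solvable.
\end{theorem}
\begin{proof}
Suppose that $\Lambda$ has a nonsolvable finite quotient. The last term of the derived series of that quotient is a nontrivial perfect group, so it has a nonabelian simple quotient $F$. The terms of the derived series of $\Lambda$ are normal in $\Gamma$. Replacing $\Lambda$ by one of them, we may assume that there is a surjection $\pi:\Lambda\rightarrow F$.

Form $H$ and $M$ as in \S 3, and let $S\subset M$ be given by Proposition \ref{section}. The group $H$ is reversing, so $S\cong F\cong A_5$ by Proposition \ref{simple}. Identify $S$ with $A_5$, and put
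$$x=(1\,2)(3\,4),\qquad y=(1\,2\,3).$$
These generate $A_4$. Let $\tau\in Aut(S)$ be conjugation by $(1\,2)$. It is an outer automorphism, and it inverts $x$ and $y$. Choose $d\in H$ with $d^2=1$ which inverts $x$ and $y$.

Fix $h\in H$ and consider the homomorphisms
$$\alpha=\pi_{hd}|S,\qquad \beta=\pi_h\circ\tau$$
from $S$ to $F$. By Proposition \ref{section}, each is trivial or an isomorphism. They agree on $x$ and $y$, hence on $A_4$. So either both are trivial or both are isomorphisms. In the second case $\beta^{-1}\alpha$ is an element of $Aut(S)=S_5$ that centralizes $A_4$, and it is therefore the identity. Thus $\alpha=\beta$ for every $h\in H$. By Lemma \ref{A5}, $\tau$ is inner, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{quaternion}]
Let $k$ be the center of $Q$ and $F$ a finite quotient of $\Lambda$. The image $Z$ of $\Lambda\cap k^*$ is central in $F$. The group $F/Z$ is a quotient of $\Lambda k^*/k^*$, which is normal in $Q^*/k^*$. By Lemma \ref{reversing} and Theorem \ref{normal}, $F/Z$ is solvable. Hence so is $F$.
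\end{proof}

\begin{corollary}\label{small}
If $q$ has dimension $3$ or $4$, every finite quotient of $Spin(q)$ is solvable.
\end{corollary}
\begin{proof}
The group $Spin(q)$ is a product of at most two groups $SL(1,Q)$, with $Q$ a quaternion algebra over an infinite field. It suffices to treat each factor. If $Q$ is a division algebra, we apply Theorem \ref{quaternion}. If $Q$ is split, then $SL(1,Q)$ is perfect and is infinite and simple modulo its center, so it has no nontrivial finite quotient.
\end{proof}

\section{\bf Solvability results}
In this section we prove the main theorem. Let $q$ have dimension at least $5$, and let $\pi:\Omega(q)\rightarrow F$ be a surjection onto a finite group. We apply \S 3 with $\Gamma=O(q)$ and $\Lambda=\Omega(q)$, and write $\overline{r}_v$ for the image of $r_v$ in $H=O(q)/N$.

Four given vectors may span a degenerate subspace. We first show that they can be moved into general position without changing their reflections in $H$.

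\begin{lemma}\label{generic}
Let $v_1,\ldots,v_4\in V$ satisfy $q(v_i)\neq 0$ and $r_{v_i}\neq 1$. Then there exist $w_1,\ldots,w_4\in V$ with $\overline{r}_{w_i}=\overline{r}_{v_i}$, spanning a $4$-dimensional subspace on which $b$ is nondegenerate.
\end{lemma}
\begin{proof}
We claim that $N$ is Zariski dense in $\SO(q)$. Since $k$ is infinite, $Spin(q)$ is dense in $\Spin(q)$ (\cite{B}, 18.3), so $\Omega(q)$ is dense in $\SO(q)$. Let $e=|F|$. The $e$-th power map of $\SO(q)$ is surjective on every maximal torus over an algebraic closure $\overline{k}$, so it is dominant. By Lemma \ref{locfin}, $N$ contains the $e$-th power of every element of $\Omega(q)$. The claim follows.

Consider the regular function
$$\delta(g_1,\ldots,g_4)=\det\big(b(g_iv_i,g_jv_j)\big)_{i,j}$$
on $\SO(q)^4$. We show that it is not identically zero. Over $\overline{k}$, choose a $4$-dimensional subspace on which $b$ is nondegenerate. It has a basis $u_1,\ldots,u_4$ on which $q$ does not vanish, and after scaling we have $q(u_i)=q(v_i)$. Neither $u_i$ nor $v_i$ is in the radical of $b$. By Witt's theorem there are isometries $g_i$ over $\overline{k}$ with $g_iv_i=u_i$. Replacing $g_i$ by $g_ir_{v_i}$ where necessary, we get $g_i\in\SO(q)(\overline{k})$ with $g_iv_i=\pm u_i$. At this point $\delta\neq 0$.

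By density, there exist $n_1,\ldots,n_4\in N$ with $\delta(n_1,\ldots,n_4)\neq 0$. Put $w_i=n_iv_i$. Then $r_{w_i}=n_ir_{v_i}n_i^{-1}$ has the same image in $H$ as $r_{v_i}$, and the Gram matrix of the $w_i$ is invertible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
By Corollary \ref{small}, we may assume that $q$ has dimension at least $5$. Since $Spin(q)$ is a central extension of $\Omega(q)$, it suffices to show that the group $F$ above is solvable. Suppose it is not.

The group $M$ is locally finite by Lemma \ref{locfin}. So is $H/M=O(q)/\Omega(q)$, which has an elementary abelian $2$-subgroup of index at most $2$. Hence $H$ is locally finite. Lift the elements of $F$ to $\Omega(q)$, and write each lift as a product of reflections. Let $E\subset H$ be generated by the images of the finitely many reflections that occur. Then $E$ is finite. It is not solvable, because $E\cap M$ maps onto $F$.

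At least one of the generators $\overline{r}_v$ of $E$ lies outside the solvable radical of $E$. Its conjugates are again images of nontrivial reflections. By Theorem \ref{four}, there are vectors $v_1,\ldots,v_4$ with $r_{v_i}\neq 1$ such that
$$E_1=\langle\overline{r}_{v_1},\ldots,\overline{r}_{v_4}\rangle\subset E$$
is not solvable. By Lemma \ref{generic}, we may assume that the $v_i$ span a $4$-dimensional subspace $W$ on which $b$ is nondegenerate.

Let $\Delta=\langle r_{v_1},\ldots,r_{v_4}\rangle$, a subgroup of $O(q_W)$. Then
$$\Delta''\subset\Omega(q_W)\subset\Omega(q).$$
The image of $\Delta''$ in $H$ is $E_1''$, which is therefore a nonsolvable finite subgroup of $M$. By Lemma \ref{locfin}, $\pi_h(E_1'')$ is nonsolvable for some $h\in H$. It follows that the composite
$$Spin(q_W)\rightarrow\Omega(q_W)\rightarrow M\xrightarrow{\ \pi_h\ }F$$
has nonsolvable image. This contradicts Corollary \ref{small}.
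\end{proof}

\begin{corollary}\label{similarities}
Let $\Gamma$ be a group with $\Omega(q)\subset\Gamma\subset GO(q)$. Then every finite quotient of $\Gamma$ is solvable. In particular, this holds for $SO(q)$, $O(q)$ and $GO(q)$.
\end{corollary}
\begin{proof}
In a finite quotient of $\Gamma$, the image of $\Omega(q)$ is normal, and it is solvable by Theorem \ref{Main}. The group $GO(q)/\Omega(q)$ is solvable, since $GO(q)/O(q)$ embeds in $k^*$.
\end{proof}

\section{\bf The Rapinchuk-Segev-Seitz conjecture and type $B_n$}
We now pass from spinor groups to reductive groups.

\begin{proof}[Proof of Theorem \ref{reductive}]
Let $\widetilde{\mathbf{G}}$ be the simply connected cover of the derived group of $\mathbf{G}$, and let $\mathbf{G}_{ad}$ be their common adjoint group. The commutator map of $\widetilde{\mathbf{G}}$ factors through a $k$-morphism $\mathbf{G}_{ad}\times\mathbf{G}_{ad}\rightarrow\widetilde{\mathbf{G}}$. This morphism also lifts the commutator map of $\mathbf{G}$. Hence the image of $\widetilde{\mathbf{G}}(k)$ contains the derived group of $\mathbf{G}(k)$.

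Let $F$ be a finite quotient of $\mathbf{G}(k)$. By assumption $\widetilde{\mathbf{G}}(k)=\prod_i Spin(q_i)$. By Theorem \ref{Main}, applied over the fields $k_i$, each factor has solvable image in $F$. These images commute with one another, so they generate a solvable group. This group contains $F'$, and therefore $F$ is solvable.
\end{proof}

\begin{proof}[Proof of Corollary \ref{types}]
Every simply connected absolutely almost simple group of type $B_n$, including $B_1=A_1$, is the spinor group of a quadratic form of dimension $2n+1$ (\cite{KMRT}, \S 26). For a biquaternion algebra $D$, the group $\mathbf{SL}(1,D)$ is the spinor group of an Albert form of $D$, which has dimension $6$ (\cite{KMRT}, \S 15, \S 16). So Theorem \ref{reductive} applies in all the cases listed.
\end{proof}

\section{\bf Octonion algebras}
The nonzero elements of an octonion division algebra $C$ form a Moufang loop $C^*$. The {\bf multiplication group} $Mlt(L)$ of a loop $L$ is the permutation group generated by all left and right multiplications. A theorem of Vesanen (\cite{Ve}) says that a finite loop with solvable multiplication group is solvable. This lets us extend the main theorem of (\cite{RSS}) to octonions.

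\begin{theorem}
Let $C$ be an octonion division algebra, and let $L$ be a finite homomorphic image of the loop $C^*$. Then the group $Mlt(L)$ and the loop $L$ are solvable.
\end{theorem}
\begin{proof}
The center $k$ of $C$ is infinite, because the norm form $n$ of $C$ is anisotropic of dimension $8$. Left and right multiplications are similarities of $n$, so $Mlt(C^*)\subset GO(n)$. The group $Mlt(C^*)$ contains the scalars and the operators
$$U_a:y\mapsto aya,\qquad U_a=n(a)r_ar_1\qquad(a\in C^*).$$
It therefore contains all products of an even number of reflections, and hence it contains $\Omega(n)$. The surjection $C^*\rightarrow L$ induces a surjection $Mlt(C^*)\rightarrow Mlt(L)$. By Corollary \ref{similarities}, the finite group $Mlt(L)$ is solvable. By Vesanen's theorem, so is $L$.
\end{proof}

\end{document}
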